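# Discrete stress-energy tensor in critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chelkak, Glazman and Smirnov defined a discrete stress-energy tensor for the loop $O(n)$ model and proved its convergence for the critical Ising model, using free fermions. We prove convergence at the other integrable point with $n=1$, which is site percolation on the triangular lattice. All multi-point correlations of the tensor with link-pattern events converge to the solutions of the conformal Ward identities with $c=0$. This holds in every bounded simply connected domain, with the same constant $3/\pi$ as in the Ising model. We also prove that the discrete derivatives of Smirnov's observable converge. The case $n\ne1$ remains open.

## 1. Introduction

Bernoulli percolation was proposed by Broadbent and Hammersley in 1957 as a model of a porous medium. In the plane, its critical point should be described by a Conformal Field Theory (CFT) [BPZ] of central charge $c=0$, and Cardy [Car] used this prediction to compute crossing probabilities. For site percolation on the triangular lattice, Cardy's formula was proved by Smirnov [Smi], and the full scaling limit was constructed by Camia and Newman [CN]. Recent preprints extend conformal invariance to critical random-cluster models on the square lattice [ADHLM, OAI].

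These results concern macroscopic events. The stress-energy tensor $T$, on which the CFT formalism rests, is microscopic: it measures the response of the model to a change of the metric at one point. In the continuum it has been constructed from SLE and conformal loop ensembles [FW, DRC, Doy].

On the lattice, Chelkak, Glazman and Smirnov [CGS] defined $T$ for the loop $O(n)$ model with $n\in[0,2]$ and $x=(2\pm\sqrt{2-n})^{-1/2}$, by differentiating Nienhuis' weights [Nie] in the angle of one rhombus. They showed that it satisfies a part of the Cauchy–Riemann equations. They also conjectured that $\delta^{-2}T$ converges to its CFT counterpart as the mesh $\delta$ tends to zero (Conjecture T). Their main theorems prove this, together with the convergence of two-point correlations, for the Ising model ($n=1$, $x=1/\sqrt3$). That proof, like the lattice Virasoro algebras of [HKV], relies on free fields. We know of no earlier convergence theorem for a lattice stress-energy tensor in a model without them.

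Here we treat percolation ($n=x=1$). In this model $T$ involves the flip of one edge of the triangulation, a perturbation considered by Beffara [Bef] in connection with universality. The direct bound on the effect of a local perturbation is the four-arm probability $\delta^{5/4+o(1)}$; see [CF] for local fields living at that scale. The tensor lives at the smaller scale $\delta^2$, so one has to prove a cancellation and then identify what is left.

### 1.1. Loop $O(1)$ model: the observable

Consider the hexagonal lattice with edges of length $\delta$ and horizontal rows of faces. A *discrete domain* is a simply connected finite union of faces. Its graph consists of the vertices and edges of these faces, and of one outward *boundary half-edge* at each vertex of degree two. The *midedges* are the midpoints of the edges and the free ends of the boundary half-edges.

Let $U$ be an even set of midedges, called *disorders*. Then $\mathrm{Conf}(U)$ is the set of collections of half-edges in which all vertices have even degree and the midedges of odd degree are those of $U$. It has $2^{\#\text{faces}}$ elements, and $\mathbb P,\mathbb E$ refer to the uniform measure on it. A configuration consists of loops and of paths that pair the points of $U$. This pairing is its *link pattern*.

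Suppose that $U$ consists of boundary midedges $u_1,\dots,u_{2N}$, listed counterclockwise. Then the configuration is the set of domain walls of a uniform blue–yellow colouring of the faces, with the arcs $(u_1u_2),(u_2u_3),\dots$ coloured blue, yellow, and so on. For $N=2$ we speak of a *quad*, and write $\mathcal C$ for the event that a blue path joins the two blue arcs.

Let $e$ be an edge with unit direction $\pm\rho_e$. The two dual triangles centred at its endpoints form a rhombus $\lozenge_e$, whose corners are always assumed to be centres of faces of the domain. A configuration $\omega$ enters $\lozenge_e$ through zero, two or four sides. Put $s_e=-1$ if it enters through exactly two adjacent sides, and $s_e=1$ otherwise. If it enters through all four, let $\omega^e$ be obtained by reconnecting the two arcs in $\lozenge_e$ in the other planar way. Otherwise let $\omega^e=\omega$.

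**Definition 1.1.** For an observable $X$, an edge $e$ and a vertex $v$, set
$$
t_eX(\omega)=\frac{s_e}{2\sqrt3}\,X(\omega)+\frac2{\sqrt3}\big(X(\omega^e)-X(\omega)\big),\qquad T(v)=\frac23\sum_{e\ni v}\bar\rho_e^{\,2}\,t_e .
$$

This is the tensor of [CGS] at $n=x=1$; see Section 2.1. We apply it to the following observables. Let $D$ be a discrete subdomain containing no disorder. Given the configuration outside $D$, the one inside is uniform in $\mathrm{Conf}(B)$, where $B$ is the set of occupied boundary half-edges of $D$. An observable is *$D$-regular* if it depends on the configuration in $D$ only through its link pattern on $B$. It may depend arbitrarily on the outside. Every function of the link pattern of $U$ is regular.

For $r\ge2\delta$, we write $D_r(w)$ for the union of the faces with centres within distance $r$ of $w$. We identify an edge with its midpoint.

### 1.2. Percolation: convergence statements

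Domains converge in the Carathéodory sense. That is, the $\Omega_\delta$ are uniformly bounded, and there are conformal maps $\psi_\delta:\Omega_\delta\to\mathbb D$ and $\psi:\Omega\to\mathbb D$ such that $\psi_\delta^{-1}\to\psi^{-1}$ locally uniformly and $\psi_\delta(u_j^\delta)\to\psi(u_j)$. The prime ends $u_j$ are distinct. No regularity of $\partial\Omega$ is assumed. Fix a conformal map $\varphi:\Omega\to\mathbb H$ with $x_j=\varphi(u_j)$ finite and increasing.

The probability of a link pattern $\alpha$ converges to a smooth Möbius invariant function $\mathcal Z_\alpha(x)$; see Section 3.1. Put $W_\alpha(\varnothing;x)=\mathcal Z_\alpha(x)$ and
$$
W_\alpha(y_1,\dots,y_m;x)=\Big[\sum_{j=1}^{2N}\frac{\partial_{x_j}}{y_1-x_j}+\sum_{i=2}^m\Big(\frac{\partial_{y_i}}{y_1-y_i}+\frac2{(y_1-y_i)^2}\Big)\Big]W_\alpha(y_2,\dots,y_m;x).\tag{1.1}
$$
These are the Ward identities with $c=0$ and boundary fields of weight $0$.

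**Theorem 1.** *Let $(\Omega_\delta;u_1^\delta,\dots,u_{2N}^\delta)\to(\Omega;u_1,\dots,u_{2N})$. Let $e_1,\dots,e_m$ be edges with fixed directions $\rho_1,\dots,\rho_m$ that converge to distinct points $w_1,\dots,w_m\in\Omega$. Then, for every link pattern $\alpha$,*
$$
\delta^{-2m}\,\mathbb E[t_{e_1}\cdots t_{e_m}\mathbf 1_\alpha]\ \longrightarrow\ \Big(\frac3{2\pi}\Big)^m\sum c_1\cdots c_m\,W_\alpha(y_1,\dots,y_m;x).\tag{1.2}
$$
*The sum has $2^m$ terms: each pair $(y_i,c_i)$ is either $(\varphi(w_i),\rho_i^2\varphi'(w_i)^2)$ or its complex conjugate. In particular, for vertices $v_i\to w_i$,*
$$
\delta^{-2m}\,\mathbb E[T(v_1)\cdots T(v_m)\mathbf 1_\alpha]\ \longrightarrow\ \Big(\frac3\pi\Big)^m\prod_{i=1}^m\varphi'(w_i)^2\cdot W_\alpha(\varphi(w_1),\dots,\varphi(w_m);x).
$$

For example, in a quad, $\delta^{-2}\mathbb E[T(v)\mathbf 1_{\mathcal C}]\to\frac3\pi\mathcal T_\Omega(w)$, where
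$$
\mathcal T_\Omega(w)=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\,\varphi'(w)^2\,\frac{\prod_{i<j}(x_j-x_i)^{1/3}}{\prod_j(\varphi(w)-x_j)}.\tag{1.3}
$$

The main step is the following bound. By (1.3), its exponent is optimal.

**Theorem 2.** *There is an absolute constant $C$ with the following property. If $|Y|\le1$ and $Y$ is regular in each of the disjoint discs $D_{r_1}(e_1),\dots,D_{r_m}(e_m)$, then*
$$
|\mathbb E[t_{e_1}\cdots t_{e_m}Y]|\le\prod_{i=1}^m C(\delta/r_i)^2 .
$$

Now mark three boundary points and let $\tau=e^{2\pi i/3}$. On $\mathrm{Conf}(u_1,u_2,u_3,z)$, put $X(z)=\tau^j$ if $z$ is linked to $u_j$. Then $F_\delta(z)=\mathbb E[X(z)]$ is Smirnov's observable in the form given in [KS]. It converges to the conformal map $F$ of $\Omega$ onto the triangle with vertices $F(u_j)=\tau^j$. Write $F(z)=f(\varphi(z);x)$.

**Theorem 3.** *Let $(\Omega_\delta;u_1^\delta,u_2^\delta,u_3^\delta)$ converge. Let vertices $v\to w$ and midedges $z_\delta\to z$, where $w\ne z$ lie in $\Omega$.*

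*(i) With $y=\varphi(w)$ and $\xi=\varphi(z)$,*
$$
\delta^{-2}\,\mathbb E[T(v)X(z_\delta)]\ \longrightarrow\ \frac3\pi\,\varphi'(w)^2\Big[\frac{\partial_\xi}{y-\xi}+\sum_{j=1}^3\frac{\partial_{x_j}}{y-x_j}\Big]f(\xi;x).
$$

*(ii) If $\zeta$ is a vector joining the centres of two adjacent faces, then $(F_\delta(z_\delta+\zeta)-F_\delta(z_\delta))/\zeta\to F'(z)$.*

The direct bound on the increment in (ii) is the three-arm probability $\delta^{2/3+o(1)}$.

**Remark 1.2.** Conjecture T is stated in [CGS] for empty and Dobrushin boundary conditions. At $n=x=1$ both of its sides then vanish identically, so its content lies in the correlations. The ratio $\mathbb E[t_e\mathbf 1_\alpha]/\mathbb P[\alpha]$ is the logarithmic derivative of the partition function with prescribed link pattern. Thus Theorems 1 and 3(i) are the percolation counterparts of the three convergence theorems of [CGS], for any number of insertions in Theorem 1 and for rough boundaries. We do not prove the conjecture for any $n\neq1$. Our argument needs arm estimates and the convergence of the parafermionic observable, and the latter is not known there.

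**Remark 1.3.** We insert $t_e$ into Smirnov's observable. The result is discrete holomorphic except at $\lozenge_e$, where its residue is an increment of $F_\delta$. Neither quantity has a good a priori bound, so we normalise by the unknown size of $t_e$ and pass to the limit along the worst scales. This device is borrowed from elliptic regularity theory [Sim]. The exploration in Section 3.2 is a variant of the "faces" of [GPS]. Reading $T$ off a small deformation of the boundary goes back, in the continuum, to [FW].

**Organisation of the paper.** Section 2 contains the exact identities and Section 3 the a priori estimates. Section 4 describes the correlation functions in the continuum. The theorems are proved in Section 5.

## 2. Combinatorial section

### 2.1. Stress-energy tensor as a deformation

Replace $\lozenge_e$ by a rhombus whose two acute angles $\pi/3$ become $\theta$. At $n=x=1$, Nienhuis' weights (those of [CGS] with $\sigma=0$) are as follows:

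- the empty rhombus, and an arc joining opposite sides, have weight $1$;
- an arc joining adjacent sides has weight $q(\theta)=\sqrt3/(2\sin\theta)$;
- two arcs around the corners of angle $\theta$ have weight $p(\theta)=\frac12+\frac{\sqrt3}2\cot\theta$;
- two arcs around the other corners have weight $1-p(\theta)=p(\pi-\theta)$.

Multiply all these weights by $2/(1+q)$, and let $\mathbb E^\theta[X]$ be the weighted sum of $X$, divided by $2^{\#\text{faces}}$. At $\theta=\pi/3$ we have $p=q=1$, $q'=-1/\sqrt3$ and $p'=-2/\sqrt3$. Hence
$$
\mathbb E^{\pi/3}[X]=\mathbb E[X],\qquad \partial_\theta\mathbb E^\theta[X]\big|_{\theta=\pi/3}=\mathbb E[t_eX].
$$

### 2.2. Regular observables and the conservation law

Recolouring a face at a corner of $\lozenge_e$ reverses $s_e$. Therefore $\mathbb E[t_e1]=0$ under any boundary conditions. Define
$$
a(r)=\max_B\ \sum_\alpha\big|\mathbb E[t_e\mathbf 1_\alpha]\big| ,
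$$
where $B$ runs over the even sets of boundary midedges of $D_r(e)$, the expectation is on $\mathrm{Conf}(B)$, and $\alpha$ runs over the link patterns of $B$. By the symmetries of the lattice, $a(r)$ depends only on $r/\delta$. Also $a(r)\le3$.

Let $Y$ be $D_r(e)$-regular with $|Y|\le1$. Conditioning on the outside gives
$$
|\mathbb E[t_eY]|\le a(r)\,\mathbb P\big[\text{given the outside, $Y$ depends on the link pattern in }D_r(e)\big].\tag{2.1}
$$

The next identity is the local relation of [CGS], a linearised Yang–Baxter equation. We need it for all regular observables, so we check it directly.

**Proposition 2.1.** *Let $b_1,\dots,b_6$ be the edges of a face in cyclic order, with indices modulo $6$. Let $Y$ be regular in a disc containing their rhombi. Then $\mathbb E[t_{b_k}Y]-\mathbb E[t_{b_{k+3}}Y]$ is the same for $k=1,3,5$.*

*Proof.* Condition on everything except the colour $\sigma_0=\pm$ of the face. Let $\sigma_k$ be the colour across $b_k$, and put $\Delta=Y|_{\sigma_0=+}-Y|_{\sigma_0=-}$. The conditional expectation of $4\sqrt3\,t_{b_k}Y$ equals
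$$
g_k=\sigma_{k-1}\sigma_k\sigma_{k+1}\Delta+4\cdot\mathbf 1_{\sigma_{k-1}=\sigma_{k+1}\ne\sigma_k}\,\big(Y(\omega^{b_k})-Y(\omega)\big)\big|_{\sigma_0=\sigma_k}.
$$
If the cyclic word $\sigma_1\dots\sigma_6$ has at most two sign changes, all $g_k$ vanish.

If it has four, a reconnection has the same effect as reversing $\sigma_0$. Up to symmetry the word is ${+}{+}{+}{-}{+}{-}$, ${+}{+}{-}{-}{+}{-}$ or ${+}{+}{-}{+}{+}{-}$. Then $(g_k)$ is $\Delta$ times, respectively,
$$
(-1,1,-1,3,-3,3),\qquad(-1,-1,1,1,-3,3),\qquad(-1,-1,3,-1,-1,3),
$$
and the claim holds.

If it has six, the reconnections at $b_k$ and $b_{k+3}$ give the same link pattern. Hence $g_k-g_{k+3}=-2\sigma_k\Delta$, which is the same for $k=1,3,5$. ∎

### 2.3. Smirnov's observable near a deformed rhombus

Let $\zeta_1,\dots,\zeta_4$ be the sides of $\lozenge_e$, viewed as counterclockwise vectors, with the angle $\pi/3$ between the first two. Let $z_1,\dots,z_4$ be their midpoints. Then
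$$
z_2=z_4+\zeta_1,\qquad z_3=z_1+\zeta_2,\qquad \zeta_1\zeta_2=-3\delta^2\rho_e^2 .
$$

**Proposition 2.2.** *Let $\Gamma$ be a simple counterclockwise cycle of the dual lattice inside the domain, not using the edge dual to $e$. Sum over its edges $\zeta$, with midpoints $z$. Then $\sum_\Gamma F_\delta(z)\zeta=0$. The sum $\sum_\Gamma\mathbb E[t_eX(z)]\zeta$ vanishes if $\Gamma$ does not surround $\lozenge_e$, and otherwise equals*
$$
S_\delta(e):=i\zeta_2\big(F_\delta(z_4+\zeta_1)-F_\delta(z_4)\big).
$$

*Proof.* We show that $\sum_k\mathbb E^\theta[X(z_k)]\zeta_k=0$ around each tile, where the deformed rhombus has $\zeta_2=-e^{-i\theta}\zeta_1$. Relations of this type are due to [KS] for triangles and to [IC] for rhombi.

Fix the configuration outside the tile. It occupies one or three of the outer half-edges, and the position $z_k$ of the disorder determines the occupied inner half-edges.

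Suppose first that not all three paths from $u_1,u_2,u_3$ reach the tile. Then $X(z_k)$ does not depend on $k$. In a triangle all positions have the same weight. In the rhombus opposite sides have the same total weight. So the contribution vanishes.

Otherwise, by planarity, the paths from $u_{j-1},u_j,u_{j+1}$ arrive at three consecutive sides in counterclockwise order. In a triangle the contribution is a multiple of $\sum_k\tau^{2k}=0$. In the rhombus, the symmetry $\theta\leftrightarrow\pi-\theta$ lets us assume that these are the sides $1,2,3$. The contribution is then a multiple of
$$
q(\tau^{-1}-\tau)\zeta_1+\big(1-p\tau-(1-p)\tau^{-1}\big)\zeta_2=-\frac{3i}{2\sin\theta}\zeta_1-\frac{3ie^{i\theta}}{2\sin\theta}\zeta_2=0 .
$$

It remains to evaluate and to differentiate at $\theta=\pi/3$, using $\partial_\theta\zeta_2=-i\zeta_2=-\partial_\theta\zeta_4$, and to sum over the tiles inside $\Gamma$. ∎

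## 3. A priori estimates in the discrete

### 3.1. Known results

We use three inputs.

**(A) Arm estimates** (see [Nol]). There are $C,\eta>0$ such that the following holds for $\delta\le r\le R$.

- An annulus with radii $r,R$ is crossed by one arm with probability at most $C(r/R)^\eta$, and by six alternating arms with probability at most $C(r/R)^{2+\eta}$.
- A half-annulus is crossed by three alternating arms with probability at most $C(r/R)^2$, and by five with probability at most $C(r/R)^{2+\eta}$.

These follow from the Russo–Seymour–Welsh (RSW) estimates, the universal arm exponents and Reimer's inequality. We also use the RSW lower bound for circuits.

**(B) Smirnov's theorem** ([Smi]; [KS] for Carathéodory convergence). We have $F_\delta\to F$ locally uniformly. In quads, $\mathbb P[\mathcal C]$ converges to Cardy's function $P(\Omega)$.

**(C) Link patterns** ([LPW, Theorem B.1]; [Wu] for smoothness). For the standard approximations of a polygon, $\mathbb P[\alpha]\to\mathcal Z_\alpha(x)$. Here $\mathcal Z_\alpha$ is the pure partition function of multiple $\mathrm{SLE}_6$, a smooth Möbius invariant function.

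**Lemma 3.1.** *Fix $r_0,R_0,c>0$. Consider discrete domains of diameter at most $R_0$ that contain $B(w,r_0)$, uniformised by $\psi$ with $\psi(w)=0$. The probability that the $\psi$-image of some monochromatic path meets $B(\xi,\varepsilon)$ and leaves $B(\xi,c)$ tends to $0$ as $\varepsilon,\delta\to0$. This is uniform in the domain and in $\xi\in\overline{\mathbb D}$.*

*Proof.* By Wolff's lemma [Pom], some circle about $\xi$ with radius in $[\varepsilon,\sqrt\varepsilon]$ has a preimage of length $O(|\log\varepsilon|^{-1/2})$. The path crosses this preimage. By Beurling's estimate, a connected set of diameter $d$ has an image of diameter $O(\sqrt d)$. So the diameter of the path is bounded below, and the one-arm bound applies. ∎

### 3.2. Reduction to four interfaces

Let $D'\subset D$ be the discs $D_r(w)\subset D_R(w)$, with $r\le R/2$, and let $B$ be any boundary condition on $D$. Follow each path from $B$ until it ends or first visits a vertex of $D'$, and reveal the faces bordering the traversed edges. Let $2k$ be the number of paths stopped at $D'$. Let $\Omega'$ be the component of unrevealed faces that contains $D'$.

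We also use this exploration for concentric half-discs along a horizontal boundary, with no points of $B$ on the flat side.

**Lemma 3.2.** *Given the exploration, $\Omega'$ is a discrete domain whose marked points are the $2k$ tips, and the configuration in it is uniform. The link pattern of $B$ is a function of the exploration and of the link pattern in $\Omega'$. Moreover $\mathbb P[k\ge3]\le C(r/R)^{2+\eta}$. For half-discs, also $\mathbb P[k\ge2]\le C(r/R)^2$.*

*Proof.* The revealed faces form a stopping set connected to the exterior of $D$. So $\Omega'$ is simply connected and its colours are independent. The explored paths cut $D\setminus D'$ into sectors. Along the part of the boundary of a sector that is not on $\partial D'$, one sees a single colour. Hence the colour changes along $\partial\Omega'$ exactly at the tips.

Finally, $2k$ crossing paths give $2k$ alternating arms in an annulus, and $2k-1$ in a half-annulus. Apply (A). ∎

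A $D$-regular observable is therefore constant in $\Omega'$ when $k\le1$. When $k=2$, it has the form $Y_0+\Delta\mathbf 1_{\mathcal C}$.

**Lemma 3.3.** *Let a quad contain $D_r(e)$, with $r\ge C\delta$. Let $\mathrm{Piv}$ be the event that the paths from all four marked points visit $D_{r/2}(e)$. Then*
$$
|\mathbb E[t_e\mathbf 1_{\mathcal C}]|\le a(r/2)\,\mathbb P[\mathrm{Piv}],\qquad \mathbb P[\mathrm{Piv}]\le C\min\big(\mathbb P[\mathcal C],1-\mathbb P[\mathcal C]\big).
$$

*Proof.* The first bound is (2.1). On $\mathrm{Piv}$, both blue arcs are joined to $D_{r/2}(e)$ by blue paths. This increasing event, together with a blue circuit in $D_r(e)$ around $D_{r/2}(e)$, implies $\mathcal C$. By FKG and RSW, $\mathbb P[\mathrm{Piv}]\le C\,\mathbb P[\mathcal C]$. Now exchange the colours. ∎

The next estimate turns closeness in probability into closeness *relative to the size of $t_e$*. Suppose that a number $\Lambda_\delta$ satisfies
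$$
a(r)\le\Lambda_\delta\,r^{-2}\qquad\text{for all }r\in[2\delta,1].\tag{3.1}
$$
Put $\beta=\eta/(2+\eta)$.

**Proposition 3.4.** *Assume (3.1). If $R\le1$ and $Y$ is $D_R(e)$-regular with $|Y|\le1$, then*
$$
|\mathbb E[t_eY]|\le C_R\,\Lambda_\delta\,(\mathbb E|Y|+\delta)^\beta .
$$
*The same holds for conditional expectations given the outside of $D_R(e)$.*

*Proof.* Condition on the outside and explore down to $D_r(e)$, where $C\delta\le r\le R/2$. The case $k\le1$ contributes nothing.

When $k=2$, we have $|\Delta|\min(\mathbb P[\mathcal C],1-\mathbb P[\mathcal C])\le\mathbb E|Y|$ in $\Omega'$. So Lemma 3.3 bounds the contribution by $Ca(r/2)\,\mathbb E|Y|$. When $k\ge3$, we use (2.1). Altogether,
$$
|\mathbb E[t_eY]|\le C\Lambda_\delta\big(r^{-2}\,\mathbb E|Y|+R^{-2-\eta}r^\eta\big).
$$
Take $r=\max\big(C\delta,(\mathbb E|Y|)^{1/(2+\eta)}\big)$. If this exceeds $R/2$, the claim follows directly from (2.1). ∎

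### 3.3. Moving the disorder and the boundary

The first lemma is the argument behind the Hölder estimate of [KS]. Let $\gamma$ be a connected subgraph containing the edge of $z$. Let $\mathrm{Tri}(\gamma)$ be the event in $\mathrm{Conf}(u_1,u_2,u_3,z)$ that the paths from all three $u_j$ visit a vertex of $\gamma$.

Off this event, one path avoids $\gamma$ and determines the link pattern. So $X$ is unchanged by modifications inside $\gamma$, including those that move $z$.

**Lemma 3.5.** *For each of the three arcs, $\mathbb P[\mathrm{Tri}(\gamma)]$ is at most the probability that a blue path joins $\gamma$ to that arc.*

*Proof.* Consider the arc $(u_2u_3)$. Condition on the initial piece $\ell$ of the path from $u_1$, up to its first visit to $\gamma$. Extend $\ell$ inside $\gamma$ to $z$, and take the symmetric difference of the configuration with this extension.

The result is uniform among the configurations of $\mathrm{Conf}(u_2,u_3)$ that avoid $\ell$. This is percolation with $(u_2u_3)$ blue, the rest of the boundary yellow, and the faces along $\ell$ conditioned to be yellow. On $\mathrm{Tri}(\gamma)$ the path from $u_2$ still visits $\gamma$, and its blue side joins $\gamma$ to $(u_2u_3)$. The conditioning only lowers the probability of this event. ∎

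**Lemma 3.6.** *Let two sequences of domains with $2N$ marked boundary points have the same limit, and let them be coloured by one colouring of the plane. Then their link patterns agree with probability tending to $1$.*

*Proof.* The link pattern is determined by the blue crossings between pairs of blue arcs. So it suffices to treat quads $\Omega_\delta,\Omega'_\delta$, with crossing events $\mathcal C,\mathcal C'$. Map each quad onto a rectangle of height $1$ whose vertical sides are the blue arcs, and fix a small $s>0$.

Define $\mathcal C_+\supset\mathcal C$ by declaring blue all faces of $\Omega_\delta$ whose images come within $s$ of the vertical sides. Define $\mathcal C'_-\subset\mathcal C'$ by declaring yellow all faces of $\Omega_\delta'$ whose images come within $s$ of the horizontal sides. These are crossing events of discrete quads that converge to the preimages of slightly smaller rectangles. By (B), the limits of $\mathbb P[\mathcal C_+\setminus\mathcal C]$ and $\mathbb P[\mathcal C'\setminus\mathcal C'_-]$ tend to $0$ with $s$.

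A crossing that realises $\mathcal C_-'$ has a piece that lies in a fixed compact subset of $\Omega$ and whose image comes within $s/2$ of both vertical sides. On that compact set the two conformal maps are asymptotically equal. Hence $\mathcal C'_-\subset\mathcal C_+$ for small $\delta$, and $\mathbb P[\mathcal C'\setminus\mathcal C]\to0$. Now exchange the two sequences. ∎

## 4. Correlation functions in the continuum

### 4.1. A boundary value problem

Mark three boundary points and fix $w\in\Omega$. Write $y=\varphi(w)$ and $\xi=\varphi(z)$. For $c\in\mathbb C$, put
$$
K(y,\xi)=\frac1{y-\xi}\prod_{j=1}^3\frac{\xi-x_j}{y-x_j},\qquad G_c(z)=\big(cK(y,\xi)+\bar cK(\bar y,\xi)\big)\,\partial_\xi f(\xi;x).
$$

**Lemma 4.1.** *The function $G_c$ is the only one that*

- *is holomorphic in $\Omega\setminus\{w\}$ and continuous up to the prime-end boundary;*
- *takes values in $(\tau^{j+1}-\tau^j)\mathbb R$ on each arc $(u_ju_{j+1})$;*
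- *has at most a simple pole at $w$, with residue $-cF'(w)/\varphi'(w)^2$.*

*The values of $G_c$ on any boundary arc determine $c$.*

*Proof.* Since $\partial_\xi f=\mathrm{const}\cdot\prod_j(\xi-x_j)^{-2/3}$, the function $G_c$ vanishes at the $u_j$ and is finite at $\xi=\infty$. The bracket is real for real $\xi$, which gives the boundary condition. The residue is read off from $K$.

Let $G$ be the difference of two solutions. Then $(G/(\tau-1))^3$ is holomorphic in $\Omega$ and real on the whole boundary, hence constant. So $G$ is a constant lying on two distinct lines through $0$, and $G=0$. Finally, a function $G_c$ that vanishes on an arc vanishes identically, so $c=0$. ∎

By Möbius invariance, $Q(\xi)\partial_\xi f+\sum_jQ(x_j)\partial_{x_j}f=0$ for every quadratic polynomial $Q$. Taking $Q(\xi)=(y-\xi)^{-1}-K(y,\xi)$ gives
$$
K(y,\xi)\,\partial_\xi f=\Big[\frac{\partial_\xi}{y-\xi}+\sum_{j=1}^3\frac{\partial_{x_j}}{y-x_j}\Big]f.\tag{4.1}
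$$
For $u_4\in(u_3u_1)$ we have $X(u_4)=1+(\tau-1)\mathbf 1_{\mathcal C}$, and so $F(u_4)=1+(\tau-1)P$. Therefore
$$
G_c(u_4)=2(\tau-1)\operatorname{Re}\frac{c\,\mathcal T_\Omega(w)}{\varphi'(w)^2},\qquad\text{where}\quad \mathcal T_\Omega(w)=\varphi'(w)^2\sum_{j=1}^4\frac{\partial_{x_j}P}{y-x_j}.\tag{4.2}
$$

Cardy's function depends only on $s=\log\big|\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_2)(x_4-x_1)}\big|$, and
$$
\frac{dP}{ds}=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\Big(2\cosh\frac s2\Big)^{-2/3}.
$$
Comparing residues at $y=x_j$ shows that (4.2) agrees with (1.3). Choosing $\varphi(w)=i$ in (1.3), we see that
$$
|\mathcal T_\Omega(w)|\le C\operatorname{dist}(w,\partial\Omega)^{-2}.
$$
We also see that $\mathcal T_\Omega(w)\to0$ if this distance stays bounded below and two marked points merge as seen from $w$.

### 4.2. Variation of the boundary

Suppose that $\Omega$ contains the upper half of the disc $B(p,r)$, and that the horizontal diameter is a piece of $\partial\Omega$ without marked points. Let $\Omega^\varepsilon$ be $\Omega$ with the closed upper half-disc of radius $\varepsilon$ about $p$ removed.

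Assume that $y_0=\varphi(p)$ is finite. The image of the removed set has radius $O(\varepsilon)$ and half-plane capacity $\varepsilon^2\varphi'(p)^2+O(\varepsilon^3)$. By [Law, Section 3.4], $\Omega^\varepsilon$ is uniformised by $g\circ\varphi$, where
$$
g(y)=y+\frac{\varepsilon^2\varphi'(p)^2}{y-y_0}+O(\varepsilon^3).\tag{4.3}
$$
The error term is holomorphic, and the bound is uniform away from $y_0$.

**Lemma 4.2.** *For a quad, and with an absolute constant $C$, whenever $\varepsilon\le r/C$,*
$$
\big|\mathcal T_\Omega(p+i\varepsilon)+\varepsilon^{-2}\big(P(\Omega^\varepsilon)-P(\Omega)\big)\big|\le C\varepsilon/r^3 .
$$

*Proof.* By scaling, take $r=1$. Choose $\varphi$ finite on the diameter and at the marked points, with $\varphi(p)=0$ and $\varphi'(p)=1$. By reflection $\varphi$ is univalent in $B(p,1)$. Koebe's theorems then give $|x_j|\ge1/4$ and make the constants in (4.3) absolute.

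Each $\log|x_i-x_j|$ changes under $g$ by $-\varepsilon^2/(x_ix_j)+O(\varepsilon^3)$. The first two derivatives of $P$ in $s$ are bounded. Hence
$$
P(\Omega^\varepsilon)-P(\Omega)=-\varepsilon^2\mathcal T_\Omega(p)+O(\varepsilon^3).
$$
Finally, $\sum_j\partial_{x_j}s/(y-x_j)$ is a sum of four terms $\pm1/((y-x_i)(y-x_j))$. So $\mathcal T_\Omega$ has a bounded derivative near $p$. ∎

## 5. Convergence theorems

### 5.1. Limits under an unknown normalisation

In this subsection $\delta\to0$ along a sequence. We assume that $\Lambda_\delta$ satisfies (3.1) and that $\delta^2/\Lambda_\delta\to\lambda\in[0,\infty)$.

**Proposition 5.1.** *Let $(\Omega_\delta;u_1^\delta,u_2^\delta,u_3^\delta)$ converge, and let $e\to w\in\Omega$ with fixed direction $\rho$. Then*
$$
\Lambda_\delta^{-1}S_\delta(e)\to-3i\lambda\rho^2F'(w),\qquad G_\delta(z):=\Lambda_\delta^{-1}\mathbb E[t_eX(z)]\to G_c(z),\quad c=\tfrac{3\lambda}{2\pi}\rho^2\varphi'(w)^2 .
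$$
*The second convergence is uniform away from $w$, up to the boundary, in the coordinates $\psi_\delta$.*

*Proof. Step 1: precompactness.* Let $z,z'$ stay away from $w$, and let $|\psi_\delta(z)-\psi_\delta(z')|<\varepsilon$. Let $\gamma$ be the graph of the faces whose images meet $B(\psi_\delta(z),2\varepsilon)$. Its image has small diameter, so it is far from one of the three arcs. By Lemmas 3.5 and 3.1, $\mathbb P[\mathrm{Tri}(\gamma)]\to0$ as $\varepsilon,\delta\to0$.

Couple the two measures by taking the symmetric difference with a path in $\gamma$ from $z$ to $z'$. Then $X(z)-X(z')$ is regular in a fixed disc about $e$ and vanishes off $\mathrm{Tri}(\gamma)$. By Proposition 3.4, the functions $G_\delta$ are asymptotically equicontinuous away from $w$. They are bounded there by (2.1).

Now let $d=|z-w|$ be small and fixed. Apply (2.1) in $D_{d/2}(e)$, and Lemma 3.5 with $\gamma=D_{2d}(e)$. This gives
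$$
|G_\delta(z)|\le Cd^{-2+\eta}.\tag{5.1}
$$

*Step 2: subsequential limits.* By Proposition 2.2 and Morera's theorem, any subsequential limit $G$ is holomorphic in $\Omega\setminus\{w\}$. By (5.1), it has at most a simple pole at $w$. By Proposition 2.2 again,
$$
2\pi i\operatorname{Res}_wG=\lim\Lambda_\delta^{-1}S_\delta(e).\tag{5.2}
$$
For $z$ on the arc $(u_ju_{j+1})$, planarity gives $X(z)\in\{\tau^j,\tau^{j+1}\}$. The operator $t_e$ is real and $\mathbb E[t_e1]=0$, so $G_\delta(z)\in(\tau^{j+1}-\tau^j)\mathbb R$. By Lemma 4.1, $G=G_c$ for some $c$.

*Step 3: the residue varies slowly.* Let $h_\delta\to0$ be any translations preserving the lattice. Inserting $t_{e+h_\delta}$ in $\Omega_\delta$ is the same as inserting $t_e$ in $\Omega_\delta-h_\delta$. The two sequences of domains have the same limit.

Take $u_4$ in the arc $(u_3u_1)$. By Lemma 3.6 and Proposition 3.4,
$$
\mathbb E[t_{e+h_\delta}X(u_4)]-\mathbb E[t_eX(u_4)]=o(\Lambda_\delta).
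$$
So, along a common subsequence, the limits in Step 2 for $e$ and for $e+h_\delta$ agree on an arc. By Lemma 4.1 they have the same residue. By (5.2), $S_\delta(e+h_\delta)-S_\delta(e)=o(\Lambda_\delta)$. Since $h_\delta$ was arbitrary,
$$
\lim_{\varepsilon\to0}\ \limsup_{\delta\to0}\ \max_{|h|\le\varepsilon}\ \Lambda_\delta^{-1}|S_\delta(e+h)-S_\delta(e)|=0.\tag{5.3}
$$

*Step 4: the value of the residue.* Let $L=\lfloor\varepsilon/|\zeta_1|\rfloor$. The average of $S_\delta$ along a lattice line telescopes. By (B),
$$
\frac1L\sum_{l=0}^{L-1}S_\delta(e+l\zeta_1)=i\zeta_1\zeta_2\,\frac{F_\delta(z_4+L\zeta_1)-F_\delta(z_4)}{L\zeta_1}=-3i\delta^2\rho^2\big(F'(w)+O(\varepsilon)+o(1)\big).
$$
Together with (5.3), this proves the first claim. Then (5.2) and Lemma 4.1 identify $c$. ∎

**Corollary 5.2.** *Fix $r,R>0$. Uniformly over discrete quads $\Omega'$ of diameter at most $R$ and edges $e$ with $D_r(e)\subset\Omega'$,*
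$$
\Lambda_\delta^{-1}\mathbb E[t_e\mathbf 1_{\mathcal C}]-\tfrac{3\lambda}\pi\operatorname{Re}\big[\rho_e^2\,\mathcal T_{\Omega'}(e)\big]\to0 .
$$

*Proof.* Take any sequence of such quads and edges, and translate so that $e$ converges. Pass to a subsequence along which the direction is fixed and the domains and marked points converge.

If the limiting marked points are distinct, apply Proposition 5.1 and (4.2). Otherwise the image in $\mathbb D$ of one arc shrinks to a point. On $\mathrm{Piv}$, a monochromatic path joins this arc to $D_{r/2}(e)$. So the first term tends to $0$ by Lemmas 3.3 and 3.1. The second term tends to $0$ by Section 4.1. ∎

### 5.2. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Given the outside of all the discs, the configurations inside them are independent. The left-hand side is therefore at most $\prod_ia(r_i)$. Write $a(r)=\bar a(r/\delta)$. We must show that $R^2\bar a(R)$ is bounded.

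Suppose not. Choose $R_n\to\infty$ such that
$$
R_n^2\,\bar a(R_n)\ \ge\ \tfrac12\sup_{2\le R\le R_n}R^2\,\bar a(R)\ \to\ \infty .
$$
Put $\delta=1/R_n$ and $\Lambda_\delta=2a(1)$. Then (3.1) holds, and $\lambda=0$.

Explore $D_1(e)$ down to $D_r(e)$, for the boundary condition that attains $a(1)$. Lemma 3.2 and (2.1) give
$$
a(1)\ \le\ 2\max_{\Omega'}|\mathbb E[t_e\mathbf 1_{\mathcal C}]|+Cr^{2+\eta}a(r),
$$
where the maximum is over quads with $D_r(e)\subset\Omega'\subset D_1(e)$. By (3.1), the last term is at most $2Cr^\eta a(1)$. Fix $r$ so that this is at most $a(1)/2$. By Corollary 5.2 with $\lambda=0$, the maximum is $o(a(1))$. This is a contradiction. ∎

From now on we take $\Lambda_\delta=C\delta^2$.

*Proof of Theorem 3.* Part (i) follows from Proposition 5.1 and (4.1), since $\sum_{e\ni v}\bar\rho_e^{\,4}=0$.

For (ii), the first claim of Proposition 5.1, applied to edges $e\to z$, reads
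$$
\big(F_\delta(z_4+\zeta_1)-F_\delta(z_4)\big)/\zeta_1\to F'(z).
$$
The identity $\sum_kF_\delta(z_k)\zeta_k=0$ shows that $(F_\delta(z_1+\zeta_2)-F_\delta(z_1))/\zeta_2$ is the same number. For a given midedge, this covers the two directions not parallel to the dual edge through it. An increment in the third direction is a sum of two such increments. ∎

### 5.3. Proof of Theorem 1

We argue by induction on $m\ge0$. Fix $R>0$ so small that the discs of radius $4R$ about the $w_i$ are disjoint and lie in $\Omega$.

*Step 1: reduction to polygons.* Take two sequences of marked domains with the same limit, coupled as in Lemma 3.6. Let $Y$ be the difference of the two indicators $\mathbf 1_\alpha$, so that $\mathbb E|Y|\to0$.

Consider $\delta^{-2}\mathbb E[t_{e_m}Y\mid\text{outside of }D_R(e_m)]$. It is regular in the other discs. By Proposition 3.4 and Jensen's inequality, it is bounded and tends to $0$ in $L^1$. Repeating this $m$ times, we see that the left-hand sides of (1.2) for the two sequences differ by $o(1)$.

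The right-hand side of (1.2) is continuous in the marked domain. By a diagonal argument, it is thus enough to treat standard approximations of polygons. We may assume that the polygon has a horizontal side with $\Omega$ above it. Let $I$ be a closed segment inside that side, without marked points, on which $\varphi$ is finite. For $m=0$ the theorem now follows from (C).

Let $m\ge1$, and define
$$
Y=\delta^{-2(m-1)}\,\mathbb E\big[t_{e_2}\cdots t_{e_m}\mathbf 1_\alpha\ \big|\ \text{outside of }D_R(e_2)\cup\dots\cup D_R(e_m)\big].
$$
This observable is real, and it is bounded by Theorem 2. It is regular in every disc or half-disc that stays away from the discs $D_R(e_i)$, $i\ge2$. We must find the limit of $\delta^{-2}\mathbb E[t_{e_1}Y]$. Put
$$
V=\Omega\setminus\bigcup_{i\ge2}\overline B(w_i,2R),\qquad M_\delta(v)=\tfrac\pi3\,\delta^{-2}\,\mathbb E[T(v)Y].
$$

*Step 2: subsequential limits are holomorphic.* Fix $w\in V$, and explore a fixed disc about $w$ down to $D_r(w)$. For edges $e$ within $r/4$ of $w$, the event $k\ge3$ contributes $O(r^{2+\eta}\cdot r^{-2})$ to $\delta^{-2}\mathbb E[t_eY]$, by Theorem 2. On the event $k=2$ we use Corollary 5.2. Hence
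$$
\delta^{-2}\mathbb E[t_eY]=\tfrac3\pi\operatorname{Re}\big[\rho_e^2\,\Phi(e)\big]+O(r^\eta)+o(1),\qquad\Phi=\mathbb E\big[\mathbf 1_{k=2}\,\Delta\,\mathcal T_{\Omega'}\big].
$$
The function $\Phi$ is holomorphic and $O(r^{-2})$ in $B(w,r/2)$. So it varies by $O(r)$ over distances $r^4$ near $w$.

Since $r$ is arbitrary, the functions $M_\delta$ are locally bounded and asymptotically equicontinuous. Along a subsequence, locally uniformly in $V$,
$$
M_\delta\to M,\qquad\delta^{-2}\mathbb E[t_eY]-\tfrac3\pi\operatorname{Re}\big[\rho_e^2M(e)\big]\to0,\tag{5.4}
$$
with $M$ continuous.

Let $\nu_k$ be the outward unit normal to the edge $b_k$ of a face, so that $\rho_{b_k}^2=-\nu_k^2$. The difference in Proposition 2.1 is a lattice derivative in the direction $\nu_k$. Multiply by a smooth test function, sum by parts over the faces, and use (5.4). We find that the distribution
$$
\partial_{\nu_k}\operatorname{Re}[\nu_k^2M]=\operatorname{Re}\big[\nu_k^3\,\partial M+\nu_k\,\bar\partial M\big]
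$$
is the same for $k=1,3,5$. Now $\nu_1^3=\nu_3^3=\nu_5^3$ and $\nu_1+\nu_3+\nu_5=0$. Hence $\operatorname{Re}[\nu_k\bar\partial M]=0$ for these $k$. So $\bar\partial M=0$, and $M$ is holomorphic in $V$.

*Step 3: boundary values.* Let $p\in I$. Let $H_r$ be the union of the faces of $\Omega_\delta$ with centres within $r$ of $p$. Fix a small $\varepsilon$, and let $v$ be a vertex nearest to $p+i\varepsilon$. Let $Y^\varepsilon$ be the value of $Y$ after all faces of $H_\varepsilon$ are given the colour of the adjacent boundary arc. Consider the linear functional
$$
J_\delta(Y)=\tfrac\pi3\,\delta^{-2}\,\mathbb E[T(v)Y]+\varepsilon^{-2}\,\mathbb E[Y^\varepsilon-Y].
$$
Let $\mathcal H(\Omega)$ be the right-hand side of (1.2) for the $m-1$ points $w_2,\dots,w_m$. The induction hypothesis, applied in $\Omega$ and in $\Omega^\varepsilon$, gives
$$
J_\delta(Y)\ \to\ M(p+i\varepsilon)+\varepsilon^{-2}\big(\mathcal H(\Omega^\varepsilon)-\mathcal H(\Omega)\big).\tag{5.5}
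$$

To estimate $J_\delta(Y)$, explore a half-disc of fixed radius down to $H_r$, where $r=\varepsilon^{1-\beta/2}$. Then $J_\delta(Y)$ is the average of the same functional computed in $\Omega'$. There are three cases.

- If $k\le1$, the functional vanishes.
- If $k\ge3$, it is $O(\varepsilon^{-2})$ by Theorem 2. This event has probability $O(r^{2+\eta})$.
- If $k=2$, it equals $\Delta\,J_\delta(\mathbf 1_{\mathcal C})$, computed in the quad $\Omega'$. This event has probability $O(r^2)$.

In the last case we claim that $\limsup_{\delta\to0}\max_{\Omega'}|J_\delta(\mathbf 1_{\mathcal C})|\le C\varepsilon/r^3$. Take a convergent subsequence of maximising quads. If the marked points have distinct limits, the claim follows from Corollary 5.2, (B) and Lemma 4.2. If not, Lemma 3.1 shows that with probability tending to $1$ some marked path avoids $H_{2\varepsilon}$. Then both terms of $J_\delta(\mathbf 1_{\mathcal C})$ tend to $0$, the first by (2.1) and Theorem 2.

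Therefore the limit in (5.5) is $O(\varepsilon/r+\varepsilon^{-2}r^{2+\eta})$. Both terms are positive powers of $\varepsilon$. The bound is uniform in $p\in I$.

*Step 4: identification.* With the sum over $(y_i,c_i)$, $i\ge2$, as in (1.2), define
$$
M^*(w)=\varphi'(w)^2\Big(\frac3{2\pi}\Big)^{m-1}\sum c_2\cdots c_m\,W_\alpha(\varphi(w),y_2,\dots,y_m;x).
$$
This function is holomorphic in $V$ and across $I$.

Put $y_0=\varphi(p)$ and $\hat\varepsilon=\varepsilon^2\varphi'(p)^2$. By (4.3), passing from $\Omega$ to $\Omega^\varepsilon$ has the following effect, up to $O(\varepsilon^3)$:
$$
x_j\mapsto x_j-\frac{\hat\varepsilon}{y_0-x_j},\qquad y_i\mapsto y_i-\frac{\hat\varepsilon}{y_0-y_i},\qquad c_i\mapsto c_i\Big(1-\frac{2\hat\varepsilon}{(y_0-y_i)^2}\Big).
$$
Comparing with (1.1), we obtain
$$
\mathcal H(\Omega^\varepsilon)-\mathcal H(\Omega)=-\varepsilon^2M^*(p)+O(\varepsilon^3).
$$
By Step 3, $(M-M^*)(p+i\varepsilon)\to0$ uniformly in $p\in I$. By the Schwarz reflection principle, $M=M^*$ in the connected set $V$. In particular, the limit does not depend on the subsequence.

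By (5.4),
$$
\delta^{-2}\mathbb E[t_{e_1}Y]\ \to\ \frac3{2\pi}\Big(\rho_1^2M^*(w_1)+\overline{\rho_1^2M^*(w_1)}\Big).
$$
Since $W_\alpha$ is a rational function of the $y_i$ with real coefficients, this is (1.2). The formula for $T$ follows from $\sum_{e\ni v}\bar\rho_e^{\,4}=0$. ∎
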